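\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Global stability of the choked flow in a Laval nozzle]
{Global asymptotic stability of the choked transonic flow in a Laval nozzle for large data\vspace*{2ex}\\
{\footnotesize Invariant regions with the relative energy as a coordinate}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large-time behavior of isentropic gas in a Laval nozzle. The steady theory predicts that the nozzle chokes when the back pressure is low: the flow becomes sonic at the throat, and the discharge no longer depends on the gas downstream. Global entropy solutions are known to exist for large data, but nonlinear stability of the choked flow has been known only for small smooth perturbations.

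We prove that every bounded entropy solution of the Cauchy problem converges to the choked flow, under explicit conditions on the data at the two infinities. On any bounded interval the data are arbitrary and may contain vacuum. The area ratio of the nozzle is not restricted. Below one threshold for the back pressure, the convergence holds up to the throat, even if a shock remains in the divergent part. Below a second threshold, it holds in the whole nozzle. For a convergent nozzle, our bound on the incoming Riemann invariant is optimal. The difficulty is that the gas downstream carries an infinite amount of relative energy, which might travel upstream. To exclude this, we use the primitive of the relative energy as a coordinate and prove an invariant region on one side of a level curve of it.
\end{abstract}

\maketitle

\section{Introduction}
Isentropic gas in a duct with cross section $A(x)>0$ is described by the compressible Euler equations
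\begin{equation}\label{eqn:nozzle}
\left\{\begin{array}{l}
\rho_t+m_x=a(x)m,\\[1mm]
\displaystyle m_t+\Big(\frac{m^2}{\rho}+p(\rho)\Big)_x=a(x)\frac{m^2}{\rho},
\end{array}\right.
\qquad a=-\frac{A'}{A},\quad x\in\R .
\end{equation}
Here $\rho$ is the density, $m=\rho v$ the momentum, $v$ the velocity, and $p=\rho^\gamma/\gamma$ the pressure, with $\gamma>1$. We put $\theta=(\gamma-1)/2$, so that $c=\rho^\theta$ is the sound speed. With $u={}^t(\rho,m)$, $f(u)={}^t(m,\rho v^2+p)$ and $g(x,u)=a(x)vu$, the Cauchy problem reads
\begin{equation}\label{eqn:IP}
u_t+f(u)_x=g(x,u),\qquad u|_{t=0}=u_0 .
\end{equation}
Our duct is a Laval nozzle between two straight pipes. For some $x_-<0\le x_+$,
\begin{equation}\label{eqn:A}
A\in C^2(\R),\quad A'<0\text{ on }(x_-,0),\quad A'>0\text{ on }(0,x_+),\quad A'=0\text{ elsewhere}.
\end{equation}
The throat is at $x=0$. The case $x_+=0$ is a convergent nozzle.

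The design of rocket engines and supersonic wind tunnels rests on the steady solutions of \eqref{eqn:nozzle}; see \cite[Chapter V]{CF}. When the back pressure is low, the steady flow is subsonic before the throat, sonic at the throat and supersonic behind it. It is called {\it choked}, because a further decrease of the back pressure does not increase the discharge. In practice a nozzle is started violently, by an ignition or by the burst of a diaphragm. The use of the steady theory thus presupposes that the choked flow attracts solutions which start far away from it. The purpose of this paper is to prove this.

Let us recall what is known. The existence theory for large data is based on the compensated compactness theorems of DiPerna \cite{D2}, Ding, Chen and Luo \cite{DCL}, and Lions, Perthame, Souganidis and Tadmor \cite{LPS,LPT}. Tsuge constructed bounded solutions for a class of Laval nozzles \cite{T1}, and for general nozzles under a bound on $\int|a|\,dx$ \cite{T2}, by means of invariant regions depending on $x$. See also Cao, Huang and Yuan \cite{CHY}. Solutions of finite energy were obtained by LeFloch and Westdickenberg \cite{LW} and by Chen and Schrecker \cite{CS}. These works allow sonic states, but they do not determine the behavior as $t\to\infty$.

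Concerning that behavior, Liu \cite{L1} treated solutions of small total variation away from the sonic state. He then analyzed the possible transonic asymptotic states \cite{L2} and the stability of standing shocks \cite{L3}. Rauch, Xie and Xin \cite{RXX} proved that a standing shock of any strength in a divergent nozzle is stable under small piecewise smooth perturbations. For flows passing continuously through the sonic state, Hong, Hsu, Lin and Liu \cite{HHLL} studied the linearized problem. Nonlinear stability was proved recently by Ohnawa and Suzuki \cite{OS}, for small $H^2$ perturbations in a bounded nozzle with $A''(0)>0$. Their work concerns an initial-boundary value problem, and it also covers subsonic flows and standing shocks.

To our knowledge, the following questions have remained open.
\begin{itemize}
\item[(Q1)] Do solutions with large data, which contain strong shocks and vacuum, converge to the choked flow?
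\item[(Q2)] Is the limit independent of the gas downstream, even if that gas has no limit at infinity and keeps sending large waves toward the nozzle?
\item[(Q3)] Does the nozzle choke when a shock remains in its divergent part?
\end{itemize}
We answer them affirmatively below explicit thresholds. The statement requires some definitions.

\begin{definition}
The Riemann invariants and the first characteristic speed are
\[
w=v+\frac c\theta,\qquad z=v-\frac c\theta,\qquad \lambda_1=v-c .
\]
At the vacuum we set $v=0$, $z=+\infty$ and $w=-\infty$. Thus the vacuum satisfies every lower bound for $z$ and every upper bound for $w$.
\end{definition}

Let $\nu$ be the probability measure on $[-1,1]$ whose density is proportional to $(1-s^2)^{(1-\theta)/(2\theta)}$. The weak entropy pairs are
\begin{equation}\label{eqn:pairs}
\eta=\rho\int\psi\Big(v+\frac{sc}\theta\Big)d\nu(s),\qquad
q=\rho\int(v+sc)\,\psi\Big(v+\frac{sc}\theta\Big)d\nu(s),
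\end{equation}
where $\psi\in C^2(\R)$. If $\psi$ is convex, then $\eta$ is a convex function of $u$ \cite{LPT}.

\begin{definition}\label{def:solution}
We call $u={}^t(\rho,\rho v)$ {\it bounded} if $\rho\ge0$ and $\rho,v\in L^\infty$. Let $u_0$ be bounded. A bounded $u$ on $\R\times(0,\infty)$ is an {\it entropy weak solution} of \eqref{eqn:IP} if
\begin{equation}\label{eqn:entropy}
\int_0^\infty\!\!\int_\R\big(\eta(u)\phi_t+q(u)\phi_x+\nabla\eta(u)g(x,u)\phi\big)dxdt+\int_\R\eta(u_0)\phi(x,0)dx\ge0
\end{equation}
for all convex $\psi$ and all nonnegative $\phi\in C^1_0(\R^2)$. The choices $\psi(\xi)=\pm1,\pm\xi$ give the weak form of \eqref{eqn:IP}.
\end{definition}

We next describe the choked flow. Its Mach number $M(x)$ is the solution of
\begin{equation}\label{eqn:Mach}
\Phi(M(x))=\frac{A(x)}{A(0)},\qquad
\Phi(M):=\frac1M\Big(\frac{1+\theta M^2}{1+\theta}\Big)^{\frac{1+\theta}{2\theta}},
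\end{equation}
with $M<1$ for $x<0$ and $M\ge1$ for $x\ge0$. The flow $\bar u(x)$ is given by
\begin{equation}\label{eqn:steady}
\bar c=c_*\Big(\frac{1+\theta}{1+\theta M^2}\Big)^{1/2},\qquad \bar v=M\bar c,
\end{equation}
and its discharge is the constant $J:=A\bar m=A(0)c_*^{1+1/\theta}$. The number $c_*>0$ is determined by the state $u_-$ at $x=-\infty$. We assume
\begin{equation}\label{eqn:upstream}
\rho_->0,\qquad -\frac1\theta<\frac{v_-}{c_-}\le M(x_-),
\end{equation}
which includes every gas at rest, and we choose $c_*$ so that $w(\bar u(x_-))=w(u_-)$. Then $u_-$ is joined to $\bar u(x_-)$ by a 1-rarefaction wave, possibly trivial, with negative speeds. We define $\hat u(x,t)$ to be this wave, centered at $(x_-,-1)$, for $x\le x_-$, and to be $\bar u(x)$ for $x\ge x_-$.

The distance from $\hat u$ is measured by the relative energy
\begin{equation}\label{eqn:E}
\E(u|\hat u)=\frac12\rho(v-\hat v)^2+\frac P{\gamma-1},\qquad
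P=p(\rho)-p(\hat\rho)-p'(\hat\rho)(\rho-\hat\rho),
\end{equation}
which is comparable to $|u-\hat u|^2$ for bounded $u$. Finally, we write $\bar z=z(\bar u)$, $\bar w=w(\bar u)$, and set, for $x\ge0$,
\begin{equation}\label{eqn:k}
\alpha=\frac{\theta}{(1+\sqrt\theta)^2},\qquad
k(x)=\Big(1-\frac1\theta\Big)\bar c(x)\times
\begin{cases}M(x)^{-\theta},&1<\gamma<3,\\ M(x),&\gamma\ge3.\end{cases}
\end{equation}
Note that $k(0)=\bar z(0)$. Our main theorem is the following. Statements involving $t$ are understood outside a null set.

\begin{theorem}\label{thm:main}
Assume \eqref{eqn:A} and \eqref{eqn:upstream}. Let $u_0$ be bounded, with $u_0-u_-\in L^2(-\infty,0)$. Let $0\le X\le x_+$, and suppose that, for some $L>X$,
\begin{equation}\label{eqn:downstream}
\essinf_{x>L}A(x)^\alpha z(u_0(x))>A(X)^\alpha k(X).
\end{equation}
Then every entropy weak solution of \eqref{eqn:IP} has the following properties.
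\begin{enumerate}
\item[(i)] For $t>0$,
\[
\int_{-\infty}^XA(x)\,\E\big(u(x,t)|\hat u(x,t)\big)dx\le\int_{-\infty}^LA(x)\,\E\big(u_0(x)|\hat u(x,0)\big)dx .
\]
\item[(ii)] The solution converges to the choked flow:
\[
\lim_{t\to\infty}\int_{x_-}^X|u(x,t)-\bar u(x)|^2dx=0 .
\]
Moreover, $\int_0^TA(x)m(x,t)\,dt=JT+O(\sqrt T)$ in $L^\infty(x_-,x_+)$ as $T\to\infty$.
\item[(iii)] For every $\eps>0$ and every $[y_1,y_2]\subset(x_-,X)$, there is $T$ such that
\[
\bar z(x)-\eps\le z(u(x,t)),\quad w(u(x,t))\le\bar w(x)+\eps\quad\text{a.e. in }[y_1,y_2]\times(T,\infty).
\]
\end{enumerate}
\end{theorem}

Since $L$ is arbitrary, the assumptions concern only the behavior of $u_0$ at $\pm\infty$. Taking $X=0$ and $X=x_+$, we obtain the following result on the starting of a nozzle.

\begin{corollary}\label{cor:rest}
Assume \eqref{eqn:A} and $1<\gamma<3$. Let $u_0$ be bounded and equal to ${}^t(\rho_\pm,0)$ near $\pm\infty$, with $\rho_->0$. If
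\[
\rho_+<(1-\theta)^{1/\theta}\Big(\frac{A(0)}{A(x_+)}\Big)^{\alpha/\theta}\bar\rho(0),
\]
then every entropy weak solution converges to $\bar u$ in $L^2(x_-,0)$, and its mean discharge tends to $J$. If
\[
\rho_+<(1-\theta)^{1/\theta}\,\frac{\bar\rho(x_+)}{M(x_+)},
\]
then every entropy weak solution converges to $\bar u$ in $L^2(x_-,x_+)$.
\end{corollary}

For air, $\gamma=7/5$, we have $(1-\theta)^{1/\theta}\approx0.33$ and $\alpha/\theta\approx0.48$.

\begin{remark}
Entropy weak solutions exist for every nozzle \eqref{eqn:A} and all bounded data. Under additional restrictions this is contained in \cite{CHY,T1,T2}, and Appendix \ref{sec:existence} gives a proof in our setting. The theorem does not depend on how the solution is constructed. It uses neither uniqueness nor strong traces.
\end{remark}

\begin{remark}\label{rem:mean}
The condition $u_0-u_-\in L^2(-\infty,0)$ may be weakened to $r^{-1}\int_{-r}^0|u_0-u_-|^2dx\to0$ as $r\to\infty$. The convergence then holds in the mean: $T^{-1}\int_0^T\int_{x_-}^X|u-\bar u|^2dxdt\to0$.
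\end{remark}

\begin{remark}
Appendix \ref{sec:sharp} shows three things. For a convergent nozzle, the constant in \eqref{eqn:downstream} is optimal. The case $X=0$ includes flows which keep a standing shock forever. With a second throat, the limit may depend on the data in a bounded interval.

We do not claim that the thresholds are optimal when $x_+>0$. We do not determine the limit behind a standing shock. Nor do we treat the case $v_-/c_->M(x_-)$, in which choking would send a shock upstream.
\end{remark}

\subsection{Outline of the proof}
In this subsection we argue formally, for a smooth solution. We start from the relative energy method of Dafermos \cite{Da} and DiPerna \cite{D1}, which gives
\[
(A\E)_t+(A\F)_x+D\le0,\qquad D=A\hat v_x\,\rho(v-\hat v)^2+(A\hat v)_xP,
\]
with a flux $\F$. The choked flow accelerates and expands on both sides of the throat. Hence $D\ge0$, as for a rarefaction wave \cite{CC}, and the sonic point causes no loss.

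However, we cannot integrate this inequality over $\R$. The gas downstream differs from $\bar u$, so the integral of $\E$ is infinite. If we stop the integration at $x=X$, a boundary term $\F$ appears. It has no sign, because the solution need not be supersonic there. The main task is to show that the relative energy which enters through $x=X$ remains bounded for all time.

For this purpose we use two monotone quantities along the 1-characteristics. The first comes from the identity
\begin{equation}\label{eqn:square}
\alpha\lambda_1z+vc=\alpha\Big(v+\frac c{\sqrt\theta}\Big)^2,
\end{equation}
which holds because $1/\alpha=1+1/\theta+2/\sqrt\theta$. Since $z_t+\lambda_1z_x=-avc$, it gives
\begin{equation}\label{eqn:mono1}
(\partial_t+\lambda_1\partial_x)(A^\alpha z)=-\alpha aA^\alpha\Big(v+\frac c{\sqrt\theta}\Big)^2\ge0\qquad(x\ge0).
\end{equation}
This is the mechanism of Tsuge's invariant region; $1/\alpha$ is the constant $\mu$ of \cite{T2}. The second quantity is $Y(x,t)=\int_{-\infty}^xA\E\,dy$. We shall prove that
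\[
\F>\lambda_1\E\quad\text{if }z<\bar z,\qquad\qquad \F\ge0\quad\text{if }z\ge k .
\]
By the first inequality, $Y$ decreases along a 1-characteristic as long as $z<\bar z$.

Suppose now that $Y(X,\cdot)$ is increasing at some time and reaches a new maximum, larger than $Y(L,0)$. Then $\F<0$ at that point, so $z<k(X)\le\bar z(X)$ and $\lambda_1<0$. We follow the 1-characteristic backward into $x>X$. By \eqref{eqn:mono1}, it satisfies $A^\alpha z<A(X)^\alpha k(X)\le A^\alpha\bar z$, and hence $Y$ was larger in the past. Therefore it cannot come from the line $x=X$, nor from the part $x\le L$ of the initial line. By \eqref{eqn:downstream}, it cannot come from the part $x>L$ either. This is a contradiction.

An entropy weak solution has no characteristics in this sense. We prove instead that a region $A^\alpha z\ge\ell$ is invariant on the set $\{Y>Y(L,0)\}$. Its boundary is a level curve of $Y$, which plays a part similar to that of the shift in the theory of Leger and Vasseur \cite{LV}. Our tool is a minimum principle for $z$ whose barriers may depend on $Y$. It is proved with exponential entropies, an idea which goes back to Lax \cite{Lax}. Bounds for the Riemann invariants containing integrals of the mass and the energy were introduced by Tsuge \cite{T3}, and used for decay estimates in \cite{LST,T4}, for solutions constructed by difference schemes.

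The paper is organized as follows. Section 2 contains the relative energy inequality and the two inequalities for $\F$. Section 3 proves the minimum principle. Section 4, the central part, bounds the relative energy. Section 5 deduces the convergence. The appendices deal with the necessity of the assumptions and with existence.

\section{Preliminary}
\subsection{The Reference Solution}

\begin{lemma}\label{lem:reference}
The function $\hat u$ is a bounded Lipschitz solution of \eqref{eqn:nozzle} for $t\ge0$, and $\inf\hat\rho>0$. Moreover:
\begin{enumerate}
\item[(a)] $\hat v_x\ge0$ and $(A\hat v)_x\ge0$. Both are continuous and positive on $(x_-,0)\cup(0,x_+)$, where they do not depend on $t$.
\item[(b)] $A^\alpha\bar z$ is nondecreasing on $[0,\infty)$.
\item[(c)] For $x\ge0$, we have $k=\bar z$ where $M=1$, and $k<\bar z$ where $M>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi(1)=1$ and $\Phi'/\Phi=(M^2-1)/(M(1+\theta M^2))$. Hence $M\mapsto{\rm sgn}(M-1)\sqrt{\Phi(M)-1}$ is an increasing diffeomorphism of $(0,\infty)$ onto $\R$. Since $A-A(0)\ge0$, we have $(A')^2\le2\|A''\|_\infty(A-A(0))$, so ${\rm sgn}(x)\sqrt{A/A(0)-1}$ is Lipschitz. It follows that $M(x)$ is Lipschitz, and is $C^1$ with $M'>0$ wherever $A'\neq0$.

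By \eqref{eqn:Mach} and \eqref{eqn:steady}, $A\bar m$ and $\bar v^2+\bar c^2/\theta$ are constant, so $\bar u$ is a steady solution. As functions of $M$, the velocity $\bar v$ has a positive derivative and $\bar\rho$ has a negative one. Since $A\bar v=J/\bar\rho$, this proves (a) for $x>x_-$.

By \eqref{eqn:upstream}, $w(u_-)>0$. On the curve $w=w(u_-)$, the quantities $v$, $\lambda_1$ and $v/c$ are therefore decreasing functions of $c$. Thus \eqref{eqn:upstream} gives $\lambda_1(u_-)\le\lambda_1(\bar u(x_-))<0$. The rarefaction wave, in which $\lambda_1=(x-x_-)/(1+t)$, lies in $x<x_-$, where $A$ is constant. It is Lipschitz for $t\ge0$ and has $\hat v_x\ge0$. This completes (a).

For (b), apply \eqref{eqn:mono1} to $\bar u$ on $(0,x_+)$, where $\lambda_1(\bar u)>0$. If $\gamma<3$, then
\[
\theta(\bar z-k)/\bar c=\theta M-1+(1-\theta)M^{-\theta},
\]
which vanishes at $M=1$ and is strictly increasing for $M\ge1$. If $\gamma\ge3$, the same quantity equals $M-1$. This proves (c).
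\end{proof}

\subsection{The Relative Energy}
Let $h=c^2/(\gamma-1)$ be the enthalpy. The flux associated with \eqref{eqn:E} is
\begin{equation}\label{eqn:F}
\begin{split}
\F(u|\hat u)&=v\,\E(u|\hat u)+(p-\hat p)(v-\hat v)\\
&=m\Big\{\frac12(v-\hat v)^2+h-\hat h\Big\}-\hat v(p-\hat p).
\end{split}
\end{equation}

From now on, $u$ is an entropy weak solution. We extend $u$ and $\hat u$ to $t<0$ by their initial values. We write $\E=\E(u|\hat u)$ for all $t$. We set
\[
\F=\F(u|\hat u),\qquad D=A\hat v_x\,\rho(v-\hat v)^2+(A\hat v)_xP\qquad(t>0),
\]
and $\F=D=0$ for $t<0$. By Lemma \ref{lem:reference}, $D$ is bounded and nonnegative.

There are constants $C$ and $\Lambda$, depending on the bound of $u$, such that
\begin{equation}\label{eqn:compare}
C^{-1}|u-\hat u|^2\le\E\le C|u-\hat u|^2,\qquad|\F|\le\Lambda\E,\qquad|v|+c\le\Lambda .
\end{equation}
For $\rho\ge\hat\rho/2$ this follows from Taylor's formula. For $\rho<\hat\rho/2$, all the quantities are bounded, while $\E$ and $|u-\hat u|$ have positive lower bounds.

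\begin{lemma}\label{lem:relative}
In the sense of distributions on $\R^2$,
\begin{equation}\label{eqn:relative}
(A\E)_t+(A\F)_x+D\le0 .
\end{equation}
\end{lemma}

\begin{proof}
The choice $\psi(\xi)=\xi^2/2$ gives $\eta_*=\rho v^2/2+p/(\gamma-1)$ and $q_*=m(v^2/2+h)$, and $\nabla\eta_*\,g=aq_*$. Hence, for $t>0$,
\[
(A\rho)_t+(Am)_x=0,\quad(Am)_t+\big(A(\rho v^2+p)\big)_x=A'p,\quad(A\eta_*)_t+(Aq_*)_x\le0 .
\]
These relations may be multiplied by Lipschitz functions. With $l=\hat v^2/2-\hat h$, we have
\[
\E=\eta_*-\hat vm+l\rho+\hat p,\qquad\F=q_*-\hat v(\rho v^2+p)+lm+\hat v\hat p .
\]
Put $d=(A\hat v)_x/A$. Combining the three relations, we obtain
\[
\frac{(A\E)_t+(A\F)_x}A\le-\rho(v-\hat v)(\hat v_t+v\hat v_x)-\rho(\hat h_t+v\hat h_x)+\hat p_t+\hat v\hat p_x-(p-\hat p)d .
\]
Since $\hat u$ solves \eqref{eqn:nozzle},
\[
\hat v_t+\hat v\hat v_x=-\hat h_x,\qquad\hat h_t+\hat v\hat h_x=-\hat c^2d,\qquad\hat p_t+\hat v\hat p_x=-\hat\rho\hat c^2d .
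\]
After substitution the terms containing $\hat h_x$ cancel, and the right-hand side becomes $-\hat v_x\rho(v-\hat v)^2-dP=-D/A$. The initial terms in \eqref{eqn:entropy} add up to $\int A\E(u_0|\hat u(\cdot,0))\phi(x,0)dx$. This equals $\iint_{t<0}A\E\phi_t\,dxdt$, so the inequality holds across $t=0$.
\end{proof}

\subsection{Two Inequalities for the Flux}
The first inequality concerns the flux of relative energy across a 1-characteristic.

\begin{lemma}\label{lem:N}
Let $\hat u$ be any state with $\hat\rho>0$. If $(\rho,v)\in[0,\infty)\times\R$ and $v-c/\theta<z(\hat u)$, then
\[
\N:=\F-\lambda_1\E=c\,\E+(p-\hat p)(v-\hat v)>0 .
\]
\end{lemma}

\begin{proof}
If $\rho\le\hat\rho$, then $v-\hat v<(c-\hat c)/\theta\le0$. Both terms of $\N$ are nonnegative. The second is positive if $\rho<\hat\rho$, and the first is positive if $\rho=\hat\rho$.

Let $\rho>\hat\rho$. The derivative of $P/((\gamma-1)\rho)$ with respect to $\rho$ is $(p-\hat p)/\rho^2$. Hence
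\[
\frac{(p-\hat p)^2}2=\int_{\hat\rho}^\rho(p(r)-\hat p)r^{2\theta}dr<\rho^2c^2\int_{\hat\rho}^\rho\frac{p(r)-\hat p}{r^2}dr=\frac{\rho c^2P}{\gamma-1}.
\]
Minimizing $\N$ over $v$, we get $\N\ge\dfrac{cP}{\gamma-1}-\dfrac{(p-\hat p)^2}{2\rho c}>0$.
\end{proof}

The second concerns the flux across a fixed section at or behind the throat. The state $u$ may be subsonic, and it may flow backward.

\begin{lemma}\label{lem:F}
If $x\ge0$ and $z(u)\ge k(x)$, then $\F(u|\bar u(x))\ge0$.
\end{lemma}

\begin{proof}
The scaling $(\rho,v)\mapsto(\rho/\bar\rho,v/\bar c)$ divides $\F$ by $\bar\rho\bar c^3$. We may thus assume $\bar\rho=\bar c=1$ and $\bar v=M\ge1$. At the vacuum $\F=M/\gamma$, so let $\rho>0$.

\smallskip
{\bf Case 1}: $v\ge0$. If $(\rho-1)(v-M)\ge0$, the first line of \eqref{eqn:F} gives $\F\ge0$. Otherwise we claim that $v\ge c$. This is clear if $\rho<1$ and $v>M$. If $\rho>1$ and $v<M$, then \eqref{eqn:k} gives $z\ge(1-1/\theta)c$ for $\gamma<3$, and $z\ge(1-1/\theta)v$ for $\gamma\ge3$. Each of these inequalities means $v\ge c$.

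Now keep $m$ fixed and move $v$ toward $M$. Then $\rho=m/v$ moves toward $1$. We stop as soon as $v=M$ or $\rho=1$. The inequality $v\ge c$ persists on the way: in the first situation $v\ge1\ge c$, and in the second $v$ increases while $c$ decreases. By the second line of \eqref{eqn:F},
\[
\frac{\partial\F}{\partial v}\Big|_m=m(v-M)\Big(1-\frac{c^2}{v^2}\Big),
\]
so $\F$ does not increase on the way. At the end, $\F=v\E\ge0$.

\smallskip
{\bf Case 2}: $v<0$. Then $k<0$, so $\gamma<3$. Put $c_1=(1-\theta)M^{-\theta}\le1-\theta$ and $v=-c_1s$ with $s>0$. The condition $z\ge k$ reads $c\le c_1(1-\theta s)$, and therefore $\rho\le e^{-1-s}/M$. In particular $m(h-\bar h)\ge0$. Using $(v-M)^2\le M^2(1+s)^2$ in the second line of \eqref{eqn:F}, we find
\[
\frac\gamma M\F\ge1-\frac1e-\frac{\gamma c_1}{2e}\,s(1+s)^2e^{-s}.
\]
Here $\gamma c_1\le(1+2\theta)(1-\theta)\le9/8$, and $s(1+s)^2e^{-s}\le e^{-1}+8e^{-2}+27e^{-3}<3$. The right-hand side is thus at least $1-43/(16e)>0$.
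\end{proof}

\section{Minimum Principle for Entropy Weak Solutions}
Formally, $z_t+\lambda_1z_x+avc=0$. In this section we show that $z=z(u)$ stays above strict subsolutions of this equation. The subsolution need not be continuous in time, and its derivatives may be as rough as $u$.

\begin{proposition}\label{pro:minimum}
Let $Q=(y,y')\times(t',t'')$ be a bounded rectangle, possibly with $t'<0$. Let $b,\beta\in L^\infty(Q)$ satisfy $b_x\in L^\infty(Q)$ and $b_t\le\beta$ in the sense of distributions. Let $\eps>0$ and $S=\{(x,t)\in Q:z<b+\eps\}$. Assume that, after removal of a null set,
\begin{enumerate}
\item[(a)] $S$ lies in $\{t>0\}$, at a positive distance from the bottom and the two sides of $Q$;
\item[(b)] $\beta+\lambda_1b_x+avc\le-\eps$ on $S$.
\end{enumerate}
Then $z\ge b$ a.e. in $Q$.
\end{proposition}

\begin{proof}
Let $(\eta_n,q_n)$ be the pair \eqref{eqn:pairs} with $\psi(\xi)=e^{-n\xi}$. Put
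\[
c_n=c\,\kappa\Big(\frac{nc}\theta\Big),\qquad\kappa(r)=\frac{\int se^{rs}d\nu(s)}{\int e^{rs}d\nu(s)} .
\]
For $r\ge0$ we have $0\le\kappa(r)\le1$, and $\kappa(r)\to1$ as $r\to\infty$. Hence $c_n\to c$ uniformly for bounded $c$. We note that $\nabla\eta\,g=av\rho\,\partial_\rho\eta$, where the derivative is taken at fixed $v$. Since $\nu$ is even, \eqref{eqn:pairs} gives
\[
q_n=(v-c_n)\eta_n,\qquad\nabla\eta_n\,g=av(1+nc_n)\eta_n .
\]
Let $\chi$ be the indicator function of $\{t>0\}$. Since $u=u_0$ for $t<0$, \eqref{eqn:entropy} reads
\begin{equation}\label{eqn:exp}
\iint_{\R^2}\eta_n\big\{\phi_t+\chi(v-c_n)\phi_x+\chi av(1+nc_n)\phi\big\}dxdt\ge0 .
\end{equation}

By (a), there is a smooth $\omega_1\ge0$ which vanishes near the bottom and the sides of $Q$ and equals $1$ near $S$. Let $\omega_2(t)\ge0$ be smooth, nonincreasing, and zero near $t''$. Put $\omega=\omega_1\omega_2$. We take $\phi=\omega e^{nb^\delta}$ in \eqref{eqn:exp}, where the superscript denotes mollification with a nonnegative kernel. Since $b^\delta_t\le\beta^\delta$ and $\eta_n\ge0$, the limit $\delta\to0$ gives, by bounded convergence,
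\[
\iint_Q\eta_ne^{nb}\,\Gamma_n\,dxdt\ge0,
\]
where
\[
\Gamma_n=n\omega\big\{\beta+\chi(v-c_n)b_x+\chi avc_n\big\}+\chi av\omega+\omega_t+\chi(v-c_n)\omega_x .
\]

On $S$ we have $\chi=1$, $\omega=\omega_2$, $\omega_t\le0$ and $\omega_x=0$. By (b), for large $n$,
\[
\Gamma_n\le(C-n\eps/2)\,\omega_2\le-\omega_2\quad\text{on }S .
\]
On $Q\setminus S$ we have $\Gamma_n\le Cn$. We also have $\eta_ne^{nb}\le\rho e^{-n\eps}$ there, because $v+sc/\theta\ge z\ge b+\eps$ where $\rho>0$. Therefore
\[
\iint_S\omega_2\,\eta_ne^{nb}dxdt\le Cne^{-n\eps}\longrightarrow0 .
\]
At a point where $z<b$, we have $\rho>0$ and
\[
\eta_ne^{nb}=\rho\int e^{n(b-v-sc/\theta)}d\nu(s)\longrightarrow\infty,
\]
since the exponent is positive for $s$ near $-1$. By Fatou's lemma, $\{z<b,\ \omega_2>0\}$ is a null set. As $\omega_2$ is arbitrary, the proof is complete.
\end{proof}

We shall combine this with the following chain rule, which is also obtained by mollification. Suppose that $Y,Y_x,\beta\in L^\infty_{\rm loc}$ and $Y_t\le\beta$. If $H\in C^1(\R)$ is nondecreasing, then
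\begin{equation}\label{eqn:chain}
H(Y)_x=H'(Y)Y_x,\qquad H(Y)_t\le H'(Y)\beta .
\end{equation}

\section{Relative Energy Estimate of the Solutions}
Our aim in this section is the following theorem. It requires no condition on $u_0$ at $-\infty$.

\begin{theorem}\label{thm:bound}
Assume \eqref{eqn:A}, \eqref{eqn:upstream} and \eqref{eqn:downstream}. For every $T>0$ and a.e. $t\in(0,T)$,
\begin{equation}\label{eqn:goal}
\int_{x_--\Lambda(T-t)}^XA\E\,dx+\int_0^t\!\!\int_{x_-}^XD\,dxds\le\int_{x_--\Lambda T-1}^LA\,\E\big(u_0|\hat u(\cdot,0)\big)dx .
\end{equation}
\end{theorem}

\subsection{The Barrier and the Coordinate}
We first find $X\le X_0<X_1<L$ and $\ell\in\R$ such that $\zeta(x):=\ell A(x)^{-\alpha}$ satisfies
\begin{equation}\label{eqn:zeta}
\zeta\ge k\ \text{ on }[X_0,X_1],\qquad\zeta\le\bar z\ \text{ on }[X_0,\infty),\qquad\zeta\le z(u_0)\ \text{ a.e. on }(L,\infty).
\end{equation}
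If $x_+=0$, we take $X_0=0$, $X_1=L/2$ and $\ell=A(0)^\alpha\bar z(0)$. If $x_+>0$, let $\ell_0$ be the left-hand side of \eqref{eqn:downstream}. We choose $X_0\in(X,L)$ so close to $X$ that $A(X_0)^\alpha k(X_0)<\ell_0$, and put
\[
\ell=\min\{\ell_0,\ A(X_0)^\alpha\bar z(X_0)\}.
\]
Since $M(X_0)>1$, Lemma \ref{lem:reference}(c) gives $\zeta(X_0)>k(X_0)$. So the first inequality in \eqref{eqn:zeta} holds for $X_1$ close to $X_0$. The second follows from Lemma \ref{lem:reference}(b), and the third from $\ell\le\ell_0$.

We have $\zeta'=\alpha a\zeta$, and $a\le0$ for $x\ge0$. By \eqref{eqn:square}, at points with $x\ge0$ and $z\le\zeta$,
\begin{equation}\label{eqn:sub}
\lambda_1\zeta'+avc=\alpha a\Big\{\Big(v+\frac c{\sqrt\theta}\Big)^2+\lambda_1(\zeta-z)\Big\}\le K(\zeta-z),
\end{equation}
where $K=\alpha\Lambda\|a\|_\infty$.

We next define the coordinate. Let $\varphi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. With $t^+=\max\{t,0\}$, put
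\[
\varphi(x,t)=\varphi_0\big(x-x_-+\Lambda(T-t^+)\big)\qquad(t<T).
\]
Then $\varphi=1$ for $x\ge x_-$, and $\varphi_t\E+\varphi_x\F\le0$ by \eqref{eqn:compare}. Lemma \ref{lem:relative} gives
\begin{equation}\label{eqn:cut}
(\varphi A\E)_t+(\varphi A\F)_x+\varphi D\le0\qquad(t<T).
\end{equation}
For $x>X$ and $t<T$, we define
\[
Y(x,t)=\int_{-\infty}^x\varphi A\E\,dy+\int_0^{t^+}\!\!\int_{x_-}^XD\,dyds,
\]
and we let $E_0$ be the value of $Y(L,t)$ for $t<0$. Then
\begin{equation}\label{eqn:Y}
Y_x=A\E\ge0,\qquad Y_t\le-A\F .
\end{equation}
To obtain the second relation, take a test function $\phi\ge0$ supported in $\{x>X,\ t<T\}$, and test \eqref{eqn:cut} with $\int_x^\infty\phi(y,t)dy$. This is allowed because $\varphi$ vanishes for large negative $x$. Then use Fubini's theorem and $D\ge0$.

\subsection{The Invariant Region}
We claim that, for a.e. $(x,t)$ with $t<T$,
\begin{align}
Y\le E_0&\quad\text{if }X_0<x<X_1,\label{eqn:claim1}\\
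z\ge\zeta&\quad\text{if }x>X_0\text{ and }Y>E_0.\label{eqn:claim2}
\end{align}
Since $Y$ is nondecreasing in $x$, \eqref{eqn:claim1} implies \eqref{eqn:goal}.

Both statements hold for $t<0$. Indeed, $Y>E_0$ then forces $x>L$, and \eqref{eqn:zeta} applies. Fix $\tau>0$ with
\[
2\Lambda\tau\le X_1-X_0,\qquad2K\tau\le1 .
\]
Assume that both statements hold for $t<t_0$, where $0\le t_0<T$. It suffices to prove them for $t<t_1:=\min\{t_0+\tau,T\}$.

\smallskip
{\it Step 1. The set $\{Y>E_0\}$ stays away from $x=X_0$.}
By \eqref{eqn:compare} and \eqref{eqn:Y}, $Y_t-\Lambda Y_x\le0$. Together with the induction hypothesis, this gives
\begin{equation}\label{eqn:half}
Y(x,t)\le Y(x+\Lambda\tau,t-\tau)\le E_0
\end{equation}
for a.e. $(x,t)$ with $X_0<x<(X_0+X_1)/2$ and $t<t_1$.

\smallskip
{\it Step 2. Proof of \eqref{eqn:claim2}.}
Let $\sigma$ be the essential supremum of $(\zeta-z)^+$ over
\[
\Omega=\{x>X_0,\ t<t_1,\ Y>E_0\},
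\]
with $\sigma=0$ if $\Omega$ is a null set. It is finite, and we must show that it vanishes.

Choose $B>0$ such that $z\ge\zeta-B$ a.e. Let $\eps>0$ and $R>X_1$. Let $G\in C^1(\R)$ be nonincreasing, equal to $B$ on $(-\infty,E_0]$ and to $0$ on $[E_0+\eps,\infty)$. On $Q=(X_0,R+B+1)\times(-1,t_1)$, we consider
\[
b=\zeta(x)-2\eps-(K\sigma+\eps)(t-t_0)^+-G(Y)-(x+\Lambda t^+-R)^+ .
\]
Let ${\bf 1}_R$ be the indicator function of $\{x+\Lambda t^+>R\}$. By \eqref{eqn:chain} with $H=-G$ and by \eqref{eqn:Y},
\begin{align*}
b_x&=\zeta'-G'(Y)A\E-{\bf 1}_R,\\
b_t&\le\beta:=-(K\sigma+\eps){\bf 1}_{\{t>t_0\}}+G'(Y)A\F-\Lambda{\bf 1}_{\{t>0\}}{\bf 1}_R .
\end{align*}

We check the assumptions of Proposition \ref{pro:minimum}. On $S=\{z<b+\eps\}$ we have
\[
\zeta-B\le z<\zeta-G(Y)-(x-R)^+ .
\]
Hence $z<\zeta$, $Y>E_0$ and $x<R+B$ on $S$. Up to a null set, \eqref{eqn:half} then gives $x\ge(X_0+X_1)/2$ on $S$, and the induction hypothesis \eqref{eqn:claim2} gives $t>t_0$. This proves (a). On $S$ we further have
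\[
\beta+\lambda_1b_x+avc=-\eps+\big(\lambda_1\zeta'+avc-K\sigma\big)+G'(Y)A\N-(\Lambda+\lambda_1){\bf 1}_R .
\]
The second term is nonpositive by \eqref{eqn:sub}, because $S\subset\Omega$. The third is nonpositive by Lemma \ref{lem:N}, because $z<\zeta\le\bar z$ and $G'\le0$. The last is nonpositive by \eqref{eqn:compare}. This proves (b).

Consequently $z\ge b$ a.e. in $Q$. Letting $R\to\infty$ and then $\eps\to0$, we obtain $z\ge\zeta-K\sigma\tau$ a.e. in $\Omega$. Thus $\sigma\le\sigma/2$, and $\sigma=0$.

\smallskip
{\it Step 3. Proof of \eqref{eqn:claim1}.}
Consider the strip $(X_0,X_1)\times(-\infty,t_1)$. At a.e. point of it where $Y>E_0$, Step 2 and \eqref{eqn:zeta} give $z\ge k$, and hence $\F\ge0$ by Lemma \ref{lem:F}. Let $H(Y)=((Y-E_0)^+)^2$. By \eqref{eqn:chain} and \eqref{eqn:Y},
\[
H(Y)_t\le-H'(Y)A\F\le0
\]
in the strip. Since $H(Y)$ is nonnegative and vanishes there for $t<0$, it vanishes in the whole strip. This completes the induction and the proof of Theorem \ref{thm:bound}. \qed

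\section{Convergence to the Choked Flow}
We now prove Theorem \ref{thm:main}. Since $\hat u(x,0)=u_-$ near $-\infty$, the right-hand side of (i) is finite by \eqref{eqn:compare}. Letting $T\to\infty$ in \eqref{eqn:goal}, we obtain (i), and also
\begin{equation}\label{eqn:integrable}
\int_0^\infty\mathcal D(t)\,dt<\infty,\qquad\mathcal D(t):=\int_{x_-}^XD(x,t)\,dx .
\end{equation}

\subsection{Convergence in $L^2$}
Let $U=(x_-,X)\setminus\{0\}$. By Lemma \ref{lem:reference}(a), on each compact subset of $U$ we have
\begin{equation}\label{eqn:coercive}
\E\le CD\qquad(t>0).
\end{equation}
Take $0\le\phi\in C^1_0(U)$ and set $I(t)=\int\phi A\E\,dx$. By \eqref{eqn:compare}, \eqref{eqn:relative} and \eqref{eqn:coercive}, we have $I\le C\mathcal D$ and, in the sense of distributions, $I'\le C\mathcal D$. Hence, for a.e. $t>1$,
\[
I(t)\le\int_{t-1}^t(I+C\mathcal D)\,ds\le2C\int_{t-1}^t\mathcal D\,ds,
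\]
and this tends to $0$ by \eqref{eqn:integrable}. Since $\E$ is bounded and $\phi$ is arbitrary,
\begin{equation}\label{eqn:L2}
\lim_{t\to\infty}\int_{x_-}^X\E\,dx=0 .
\end{equation}
This is the first assertion of (ii).

By the conservation of mass, the function $x\mapsto\int_0^T(Am-J)\,dt$ is Lipschitz, uniformly in $T$. Its mean over a fixed compact interval in $U$ is $O(\sqrt T)$, by the Schwarz inequality, \eqref{eqn:coercive} and \eqref{eqn:integrable}. This proves the second assertion of (ii).

Under the assumption of Remark \ref{rem:mean}, the right-hand side of \eqref{eqn:goal} is $o(T)$. Thus $\int_0^T\mathcal D\,dt=o(T)$, and the remark follows from \eqref{eqn:coercive} and the boundedness of $\E$.

\subsection{Pointwise Estimate of the Riemann Invariants}
We prove (iii), first for $z$. Fix $y_0\in(x_-,y_1)$ and a smooth $\phi(x)\ge0$, equal to $0$ for $x\le x_-$ and to $1$ for $x\ge y_0$. For $T>1$, we define on $Q=(y_0,X)\times(T-1,T+1)$
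\[
Y^T(x,t)=\int_{x_-}^x\phi A\E\,dy-\int_{T-1}^t\int_{x_-}^{y_0}\phi'A\F\,dyds .
\]
As in \eqref{eqn:Y}, we have $Y^T_x=A\E$ and $Y^T_t\le-A\F$. By \eqref{eqn:compare} and \eqref{eqn:L2}, $\|Y^T\|_{L^\infty(Q)}\to0$ as $T\to\infty$.

Choose $B>0$ with $z\ge\bar z-B$ a.e. Let $\Theta\ge0$ be a smooth function on $[y_0,X]\times[-1,1]$, equal to $B$ near the bottom and the sides, and to $0$ on $[y_1,y_2]\times[0,1]$. With a constant $K_1>0$ to be chosen, put
\[
b=\bar z(x)-3\eps-\Theta(x,t-T)+K_1Y^T,\qquad\beta=-\Theta_t-K_1A\F .
\]
Then $b_t\le\beta$ and
\[
\beta+\lambda_1b_x+avc\le C-K_1A\N,
\]
where $C$ does not depend on $T$ or $K_1$. By Lemma \ref{lem:N} and compactness in the variables $(x,\rho,v)$, the function $A\N$ has a positive lower bound, independent of $T$, on the set where $z\le\bar z-\eps$. We fix $K_1$ so that $C-K_1A\N\le-\eps$ on that set.

For all large $T$ we have $K_1|Y^T|\le\eps$, and hence $b+\eps\le\bar z-\eps-\Theta$. Both assumptions of Proposition \ref{pro:minimum} are then satisfied. We obtain $z\ge b\ge\bar z-4\eps$ a.e. in $[y_1,y_2]\times(T,T+1)$, for all large $T$. Since $\eps$ is arbitrary, this is the required bound for $z$.

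This argument used only the inequality $(A\E)_t+(A\F)_x\le0$, \eqref{eqn:compare}, \eqref{eqn:L2}, Lemma \ref{lem:N} and Proposition \ref{pro:minimum}. All of them remain valid after the reflection $(x,m)\mapsto(-x,-m)$ of $u$, $\bar u$ and $A$, which exchanges $z$ and $-w$. The bound for $w$ follows, and Theorem \ref{thm:main} is proved. \qed

\appendix

\section{Necessity of the Assumptions}\label{sec:sharp}
The examples below are made of steady flows and rarefaction waves. We assume \eqref{eqn:upstream} with strict inequalities.

\smallskip
{\bf Example 1.} {\it If $x_+=0$, the constant in \eqref{eqn:downstream} cannot be lowered.}

In this case \eqref{eqn:downstream} reads $\essinf_{x>L}z(u_0)>\bar z(0)$. For $M_0<1$, define $\tilde M(x)<1$ by $\Phi(\tilde M)=\Phi(M_0)A/A(0)$. Let $\tilde u$ be the steady flow given by \eqref{eqn:steady} with $\tilde M$ in place of $M$, normalized by $w(\tilde u(x_-))=w(u_-)$. As $M_0\to1$, $\tilde u$ tends to $\bar u$ uniformly. For $M_0$ near $1$ we have $\tilde M(x_-)>v_-/c_-$, so $u_-$ can be joined to $\tilde u$ by a 1-rarefaction wave in $x<x_-$. The resulting solution equals $\tilde u\ne\bar u$ in the nozzle for all time. On $x>0$, its invariant $z$ is a constant arbitrarily close to $\bar z(0)$.

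\smallskip
{\bf Example 2.} {\it If $\gamma<3$ and $r=A(x_+)/A(0)$ is large, Theorem \ref{thm:main} with $X=0$ includes flows with a standing shock.}

Normalize $c_*=1$. At $x_s\in(0,x_+)$, join $\bar u(x_s)$ to the subsonic state with the same $m$ and $\rho v^2+p$. This is an admissible 1-shock of speed zero. Use $\hat u$ for $x<x_s$. For $x>x_s$ use the subsonic steady flow, which exists because $A$ is nondecreasing there. As $x_s\to x_+$, the state in the exit pipe tends to the state $u^\sharp$ behind a standing shock at $x_+$. Since $\bar m(x_+)=1/r$ and $\bar c^2\le\bar v^2\le1+1/\theta$ at $x_+$, we have
\[
p(\rho^\sharp)\le(\bar\rho\bar v^2+\bar p)(x_+)\le C/r,\qquad z(u^\sharp)\ge-Cr^{-\theta/\gamma},
\]
with $C$ depending only on $\gamma$. Now $\gamma=1+2\theta<(1+\sqrt\theta)^2$, so $\alpha<\theta/\gamma$. Hence $r^\alpha z(u^\sharp)>1-1/\theta=k(0)$ for large $r$. Thus \eqref{eqn:downstream} holds with $X=0$ when $x_s$ is close to $x_+$. In particular, that condition does not imply convergence to $\bar u$ in the whole nozzle.

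\smallskip
{\bf Example 3.} {\it With two throats, the data at infinity do not determine the limit.}

This is the classical starting problem of a supersonic wind tunnel; for multiple steady states see \cite{EGM,L2}. Put a standing shock at $x_s$ as above. Across it the discharge is unchanged and $v^2+c^2/\theta$ decreases. The steady flow behind it therefore becomes sonic at an area $A_2\in(A(0),A(x_s))$. Let the duct contract beyond $x_+$ to the area $A_2$ and then remain straight. This duct carries two steady flows with the same upstream state. One has the shock and is sonic at the exit. The other is supersonic for all $x>0$. Each can be continued to the vacuum by a 1-rarefaction wave with nonnegative speeds. We obtain two solutions whose data agree outside a bounded interval and whose limits differ.

\section{Existence of Entropy Weak Solutions}\label{sec:existence}
For completeness, we show that the class of Definition \ref{def:solution} is never empty. The invariant region is of the type introduced in \cite{T1,T2}.

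\begin{proposition}
Under \eqref{eqn:A}, the problem \eqref{eqn:IP} has an entropy weak solution for every bounded $u_0$.
\end{proposition}

We use two known results, valid for all $\gamma>1$ \cite{DCL,D2,LPS,LPT}.
\begin{enumerate}
\item[(F1)] If $a=0$, all bounded data admit an entropy weak solution, and it preserves the bound $|v|+c/\theta\le V$.
\item[(F2)] Suppose that a sequence is uniformly bounded and that $\eta_t+q_x$ is precompact in $H^{-1}_{\rm loc}$ for all pairs \eqref{eqn:pairs}. Then a subsequence converges a.e.
\end{enumerate}

\begin{proof}
Choose $V$ so large that $-Z\le z(u_0)$ and $w(u_0)\le W$, where
\[
Z(x)=V\Big(\frac{A(0)}{A(\max\{x,0\})}\Big)^\alpha,\qquad W(x)=V\Big(\frac{A(0)}{A(\min\{x,0\})}\Big)^\alpha .
\]
Note that $Z,W\le V$. Let $\tilde v$ be the truncation of $v$ to $[-V,V]$, and let $\tilde g=a\tilde vu$.

{\it Step 1. The problem with source $\tilde g$.}
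Let $\delta>0$ be small. On each interval $(j-1)\delta<t<j\delta$, we define $u^\delta$ by (F1). Let $u_j$ be its weak limit as $t\uparrow j\delta$. We restart from $u_j+\delta\tilde g(x,u_j)$. This leaves $v$ unchanged and multiplies $c$ by at most $1+C\delta$. Hence $|v|+c/\theta\le Ve^{Ct}$.

For convex $\psi$, weak lower semicontinuity shows that $\eta(u^\delta)_t+q(u^\delta)_x$ is bounded above by the measure carried by the lines $t=j\delta$ with density $\delta\,\nabla\eta(u_j)\tilde g(x,u_j)+O(\delta^2)$. It is also locally bounded in $W^{-1,\infty}$. Hence it is locally bounded in measures, and precompact in $H^{-1}_{\rm loc}$ by Murat's lemma \cite{M}. Every $\psi\in C^2$ is a difference of convex functions, so (F2) gives $u^\delta\to u$ a.e. along a subsequence.

Let $u^\delta_*=u_j$ for $(j-1)\delta<t<j\delta$. By the conservation laws, $u^\delta_*\rightharpoonup u$. By the energy inequality, $\limsup\iint\phi\,\eta_*(u^\delta_*)\le\iint\phi\,\eta_*(u)$ for test functions $\phi\ge0$. Since $\eta_*$ is strictly convex, $u^\delta_*\to u$ in $L^1_{\rm loc}$. Therefore $u$ satisfies \eqref{eqn:entropy} with $\tilde g$ in place of $g$.

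{\it Step 2. Removal of the truncation.}
Fix $T$, and let $|v|+c\le\Lambda$ for $t<T$. There Proposition \ref{pro:minimum} holds with $a\tilde vc$ in place of $avc$, by the same proof. Suppose that $-Z\le z$ and $w\le W$ for $t<t_0$, where $0\le t_0<T$. Let $\sigma$ be the essential supremum of $\max\{-Z-z,\,w-W,\,0\}$ over $t<t_1:=\min\{t_0+\tau,T\}$. Then $|v-\tilde v|\le\sigma$. On the set $\{z<-Z,\ t<t_1\}$ we have
\[
-\lambda_1Z'+a\tilde vc\le K_2\sigma,
\]
with $K_2$ independent of $t_0$ and $\tau$. For $x>0$ this follows from \eqref{eqn:sub} with $\zeta=-Z$. For $x<0$ it follows from $Z'=0$, $a\ge0$ and $2v=w+z\le\sigma$.

We apply Proposition \ref{pro:minimum} on a sufficiently wide rectangle, with $-1<t<t_1$, to
\[
b=-Z-2\eps-(K_2\sigma+\eps)(t-t_0)^+-(|x|+\Lambda t^+-R)^+ .
\]
Letting $R\to\infty$ and $\eps\to0$, we get $-Z-z\le K_2\sigma\tau$. By reflection, $w-W\le K_2\sigma\tau$. Hence $\sigma=0$ if $2K_2\tau\le1$. By induction, $-Z\le z$ and $w\le W$ for all time. Thus $u$ is bounded and $\tilde v=v$.
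\end{proof}

\end{document}
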